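\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{thm-restate}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage{cleveref}
\usepackage{fullpage}

\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\idx}{idx}
\newcommand{\src}{\mathit{src}}
\newcommand{\snk}{\mathit{snk}}
\newcommand{\plog}{\lambda^{O(1)}}

\begin{document}
\title{Computing the width of a dense DAG in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
The width $k$ of a directed acyclic graph (DAG) $G=(V,E)$ can be computed in linear time when $k$ is constant. For unrestricted $k$, the known algorithms exceed linear time by at least polylogarithmic factors, even on dense graphs. We remove these factors in the dense case: we compute a maximum antichain, a minimum chain cover and a minimum path cover in expected time $O(|V|^2)$ on a word RAM, with no dependence on $k$. In particular, a \emph{maximum matching of a bipartite graph on $n$ vertices can be computed in expected time $O(n^2)$}. Our algorithm accesses the edges only by looking for out-neighbors in shrinking sets of vertices. We show that all these searches together cost no more than reading the adjacency matrix a constant number of times.
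\end{abstract}

\section{Introduction}

The \emph{width} $k$ of a directed acyclic graph (DAG) $G=(V,E)$ is the maximum size of an \emph{antichain}, a set of vertices none of which reaches another. Dilworth~\cite{dilworth} proved that $k$ is also the least number of chains, or of paths, covering $V$, and Fulkerson~\cite{fulkerson} showed how to find such a cover by bipartite matching in the transitive closure. Conversely, if the edges of a bipartite graph are directed from one side to the other, then a minimum chain cover yields a maximum matching. Thus computing the width contains bipartite matching as a special case.

Antichains and path covers are used to monitor distributed programs~\cite{ikiz}, to schedule jobs under precedence constraints~\cite{bevern}, and to align sequences to pan-genomes~\cite{makinen}. Such applications have motivated the search for linear-time algorithms, mostly by treating $k$ as a parameter. Felsner et al.~\cite{felsner} obtained time $O(k|V|^2)$ for transitive DAGs, and Chen and Chen~\cite{chenchen} obtained time $O(|V|^2+k\sqrt{k}|V|)$ in general. C\'aceres et al.~\cite{caceres-width} reached linear time for every fixed $k$, namely $O(k^24^k|V|+k2^k|E|)$, and later improved this to $O(k^2|V|+|E|)$~\cite{caceres-mpc}. When $k$ is proportional to $|V|$, none of these bounds is better than $|V|^{2.5}$.

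For large $k$, progress has come from matchings and flows. On bipartite graphs with $n$ vertices and $m=\Theta(n^2)$ edges, the $O(n^{2.5})$ bound of Hopcroft and Karp~\cite{hk} was first improved by logarithmic factors~\cite{abmp,feder}, and then to matrix multiplication time~\cite{mucha}. Interior point methods achieve time $(m+n^{1.5})\log^{O(1)}n$~\cite{brand20} and $m^{1+o(1)}$~\cite{chen22,brand23}, and both bounds extend to minimum chain covers~\cite{kogan,caceres-mcc}. Combinatorial methods achieve time $n^{2+o(1)}$~\cite{chuzhoy,bbst} and $n^2\log^{O(1)}n$~\cite{bblst}. Time $n^{2+o(1)}$ has recently been obtained for more general problems too~\cite{haeupler,lilizhang}.

All these bounds exceed $n^2$ on dense inputs by an unbounded factor. To our knowledge, it was open whether time $O(n^2)$ is possible, even for bipartite matching. We show that it is.

\begin{restatable}{theorem}{mainwidth}\label{thm:width}
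Given a DAG $G=(V,E)$, we can compute a maximum antichain, a minimum chain cover and a minimum path cover of it in expected time $O(|V|^2)$.
\end{restatable}

\begin{restatable}{theorem}{mainmatching}\label{thm:matching}
Given a bipartite graph on $n$ vertices, we can compute a maximum matching and a minimum vertex cover of it in expected time $O(n^2)$.
\end{restatable}

The output is always correct, and the time is linear in the size of the adjacency matrix. For path covers the bound is also forced by the output, which can have length $\Omega(|V|^2)$~\cite{caceres-mcc}.

\paragraph{Approach.}
A first attempt is to speed up an $n^2\log^{O(1)}n$ time algorithm by packing the matrix into words, but this saves only one logarithm. A second attempt is to use the online matrix--vector algorithm of Larsen and Williams~\cite{larsen}, as Liu~\cite{liu} does for dynamic approximate matching. That algorithm remembers the sparse rectangles of the matrix that it has read, and finds the remaining entries by listing orthogonal vectors. It saves more than any power of $\log n$, but only when amortized over many queries, and it spends much more than $n^2$ time on the rectangles that it remembers.

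We keep the idea of remembering rectangles and remove this initial cost. In \Cref{sec:pairs} we list orthogonal pairs in \emph{constant} time per pair, by combining the polynomial method~\cite{razborov,awy} with word-sized checksums (\Cref{lem:pairs}). In \Cref{sec:searches} we use this to find out-neighbors in sets undergoing deletions. Each such \emph{search} costs a small fraction of $n^2$, on top of a single $O(n^2)$ term shared by all searches (\Cref{lem:search}).

We then need a matching algorithm whose remaining work is $O(n^2)$. Here we adapt the framework of Bernstein et al.~\cite{bbst,bblst}. From them we take the hierarchy of well-connected sets, the stars that stand in for those sets, the rule that an edge spanning many vertices is examined rarely, and the extraction of a cut from distance labels. In \Cref{sec:routing} we give a version for vertex cuts in which the labels are coarse and every scan of edges is a search. Instead of reversing edges, it doubles the lengths of used vertices, as in~\cite{garg,chuzhoy}. In \Cref{sec:building} we build the hierarchy with the cut-matching game~\cite{krv,louis}. \Cref{sec:algorithm} assembles the algorithm.

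\paragraph{Notation and preliminaries.}
We solve one problem that covers both theorems. An \emph{instance} is a DAG $G=(V,E)$ on $n$ vertices, with disjoint sets $L,R\subseteq V$ such that no edge enters $L$ and no edge leaves $R$. A \emph{matching} $M$ is a set of disjoint pairs $(u,v)\in L\times R$ such that $u$ reaches $v$. Vertices in $U:=L\cup R$ are \emph{unit} vertices, and the others are \emph{free}. The graph $G_M$ is $G$ plus the edge $(v,u)$ for each $(u,v)\in M$. An \emph{augmenting path} is a path in $G_M$ from an unmatched vertex of $L$ to an unmatched vertex of $R$. The \emph{deficiency} of $M$ is the size of a maximum matching minus $|M|$. By the usual alternating path argument, it equals the largest number of augmenting paths with no unit vertex in common, and any such family increases $|M|$ by its size. A \emph{separation} of a directed graph is a partition $(A,Z,B)$ of its vertices with $Z\subseteq U$ and no edge from $A$ to $B$.

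We use a word RAM with $\Theta(\log n)$-bit words and random words. We first build the adjacency matrix and a topological order of $G$, in time $O(n^2)$. Logarithms are binary, $\lambda:=\lceil\log n\rceil$, and $n$ is assumed to exceed a suitable constant. An event holds \emph{w.h.p.} if it fails with probability at most $n^{-10}$. If $z$ out of $\sigma$ items are marked, then by Chernoff's bound $O(q\lambda)$ random samples estimate $z$ w.h.p.\ up to an additive error $(z+\sigma/q)/10$. In particular, they distinguish $z\le\sigma/q$ from $z\ge2\sigma/q$.

With the integer $\tau=O(\lambda^2)$ of \Cref{lem:game}, we put
\[
\varepsilon:=\frac1{256\tau},\qquad \Delta:=\frac{2\lambda}{\varepsilon},\qquad \beta:=16\tau\lambda,\qquad c:=16\beta\Delta,\qquad \gamma:=2c\lambda .
\]
We also put $b:=2^{\lceil(\log\lambda)^3\rceil}$ and $Q:=\lambda^C$, for a constant $C$ chosen in \Cref{sec:algorithm}. Exponents hidden in $\plog$ never depend on $C$. Note that $b$ is $n^{o(1)}$ and exceeds every fixed power of $Q$.

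Finally, we use the rectangular matrix multiplication algorithm of Coppersmith~\cite{coppersmith} (see~\cite{williams} for an exposition over finite fields). It is a straight-line program of $N^2(\log N)^{O(1)}$ \textsc{and} and \textsc{xor} operations, constructible in time $N^{O(1)}$, that multiplies an $N\times N^{0.1}$ matrix by an $N^{0.1}\times N$ matrix over $\mathbb F_2$.

\section{Listing orthogonal pairs}\label{sec:pairs}

We first list pairs of orthogonal vectors, where two $0/1$ vectors are \emph{orthogonal} if they have no $1$ in a common coordinate. We allow a few additional pairs in the output, but we can spend only constant time per pair.

\begin{definition}[Suitable parameters]
A pair $(\sigma,q)$ is \emph{suitable} if $\lambda\le q\le2^{(\log\lambda)^4}$ and $2^{C_0\log^2q}\le\sigma\le2n$, where $C_0$ is a sufficiently large absolute constant.
\end{definition}

The idea of the next lemma is to compute, for a bucket of many pairs, a checksum from which its orthogonal pairs can be read off. A checksum costs only $(\log\lambda)^{O(1)}$ operations, and we size the buckets so that it can be charged to about $\sqrt\lambda$ pairs.

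\begin{lemma}\label{lem:pairs}
Let $(\sigma,q)$ be suitable. After $n^{o(1)}$ preprocessing time, spent once for each $q$, we can do the following. Given $a_1,\dots,a_\sigma,a'_1,\dots,a'_\sigma\in\{0,1\}^q$ with $z$ orthogonal pairs $(a_u,a'_v)$, we list in expected time $O(z+\sigma^2/q)$ a set of pairs $(u,v)$ that w.h.p.\ contains all of them. The input may depend on earlier outputs.
\end{lemma}
\begin{proof}
Let $t:=\lfloor\sqrt\lambda\rfloor$. In the preprocessing we choose random strings $\chi(1),\dots,\chi(q^2)$ of $20\lambda$ bits. The \emph{checksum} of a set $J\subseteq\{1,\dots,q^2\}$ is $\bigoplus_{i\in J}\chi(i)$. We store all sets of size at most $t$ in a dictionary with constant-time access by checksum~\cite{fks}. There are $q^{O(t)}=n^{o(1)}$ of them.

Given the vectors, let $D:=\lceil4\log q\rceil$, choose random bits $r_{ji}$, and define over $\mathbb F_2$
\[
f(u,v):=\prod_{j=1}^{D}\Bigl(1+\sum_{i=1}^q r_{ji}\,a_{u,i}\,a'_{v,i}\Bigr).
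\]
If $a_u$ and $a'_v$ are orthogonal, then $f(u,v)=1$. Otherwise $f(u,v)=1$ with probability $2^{-D}\le q^{-4}$. Expanding the product gives $f(u,v)=\sum_{i\le\rho}\varphi_i(u)\psi_i(v)$, with $\rho=(q+1)^D=2^{O(\log^2q)}$ terms.

Let $z_u$ be the number of orthogonal pairs in row $u$. By sampling we find $\tilde z_u$ with $z_u+\sigma/q\le\tilde z_u\le3(z_u+\sigma/q)$. Let $g_u$ be the largest power of two not exceeding $t\sigma/(8\tilde z_u)$, so that $1\le g_u\le q^2$. Permute the columns randomly, and cut row $u$ into \emph{buckets} of $g_u$ consecutive columns, the last one possibly shorter. The total number of buckets is $O(\sum_u\tilde z_u/t)=O((z+\sigma^2/q)/t)$.

For a bucket $I$ of row $u$, let $i_v$ be the position of column $v$ in $I$, and let $J:=\{i_v: v\in I,\ f(u,v)=1\}$. The checksum of $J$ is
\[
\bigoplus_{i\le\rho}\varphi_i(u)\cdot\Bigl(\bigoplus_{v\in I}\psi_i(v)\,\chi(i_v)\Bigr).
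\]
Thus, for all rows with the same $g_u$, the checksums form the product of a matrix of bits and a matrix of strings, with inner dimension $\rho$. We compute it in $N\times N$ tiles, where $N:=\rho^{10}$. We run Coppersmith's program with bitwise operations on words, which treats all $20\lambda$ bit positions at once. The cost per checksum is $(\log N)^{O(1)}=(\log\lambda)^{O(1)}\le t$. Sampling, forming the matrices and padding the tiles, for all $O(\log q)$ bucket sizes, take time $\sigma2^{O(\log^2q)}\le\sigma^2/q$. The program itself is built in the preprocessing.

For every bucket we look up its checksum. If a set is found we output its columns, and otherwise we output the whole bucket. An ideal decoder would output $J$ if $|J|\le t$, and the whole bucket otherwise. A run with the ideal decoder is independent of $\chi$, and two distinct sets have the same checksum with probability at most $n^{-20}$. Hence w.h.p.\ the two decoders agree on all buckets, and no orthogonal pair is missed.

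It remains to bound the cost of buckets with $|J|>t$. Such a bucket contains more than $t$ orthogonal pairs, or a non-orthogonal pair with $f=1$. The first event has probability at most $\binom{g_u}{t}(z_u/\sigma)^t\le(e/8)^t\le q^{-2}$, and the second at most $g_uq^{-4}\le q^{-2}$. As $g_u\le q^2$, these events add $O(1)$ expected time per bucket. Every bucket therefore costs $O(t)$ in expectation.
\qed\end{proof}

\section{Maintaining out-neighbors under deletions}\label{sec:searches}

We now describe the operation through which our algorithm finds edges.

\begin{definition}[Search]
A \emph{search} in a directed graph starts with a set $W$ of vertices and supports two operations: delete a vertex from $W$; and, given a vertex $u$, return an out-neighbor of $u$ in $W$ or report that none exists.
\end{definition}

On $\sigma$ vertices, a search takes $O(\sigma^2)$ time plus $O(1)$ per operation, by keeping one pointer into each row of the matrix. The following lemma shows that searches in the same graph can share almost all of this cost.

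\begin{lemma}\label{lem:search}
Consider a directed graph on $\sigma$ vertices with constant-time adjacency tests, and let $s\ge\lambda$ be an integer such that $(\sigma,s^5)$ is suitable. We can support $p$ searches with $p'$ operations in total, interleaved adaptively, in expected time
\[
O\bigl(\sigma^2+p\,\sigma^2/s+p's^2\bigr).
\]
Each answer is correct w.h.p., and a returned vertex is always an out-neighbor.
\end{lemma}

\begin{algorithm}[t]
\DontPrintSemicolon
\SetKwProg{Fn}{Function}{:}{}
\Fn{$list(Y,W)$}{
 \lFor{$u\in Y$}{$out[u]\gets$ the entries of $\Lambda_u$ that lie in $W$}
 obtain a superset of the unseen pairs of $Y\times W$ from \Cref{lem:pairs}\;
 add to $out$ those of these pairs that are edges from $Y$ to $W$, without repetitions\;
 $Y'\gets$ the heavy vertices of $Y$\;
 \If{$|Y'|\ge\sigma/s^3$}{
  record $(Y',W)$, and append $out[u]$ to $\Lambda_u$ for each $u\in Y'$\;
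 }
 \Return $out$\;
}
\caption{\label{alg:list}Function $list(Y,W)$ returns all edges from $Y$ to $W$, assuming that each vertex of $Y$ has at most $4\sigma/s^2$ of them. The recorded rectangles and the lists $\Lambda_u$ are shared by all searches.}
\end{algorithm}

\begin{proof}
Let $\delta:=\sigma/s^2$. A search performs a \emph{refresh} at its start and after every $\lfloor\delta\rfloor$ deletions, so it performs $O(s^2)$ of them. A refresh tests by sampling every vertex that has no \emph{private list} in this search yet. The test accepts vertices with at most $2\delta$ out-neighbors in $W$, and rejects those with at least $4\delta$. For the set $Y$ of accepted vertices, $list(Y,W)$ (\Cref{alg:list}) finds their out-neighbors in $W$, and these become their private lists.

If a queried vertex $u$ has a private list, we discard deleted vertices from its front and answer from it. Otherwise $u$ still has more than $\delta$ out-neighbors in $W$, and testing random vertices finds one in $O(s^2)$ expected time. The private lists of one search have total length at most $4\delta\sigma$.

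We turn to $list$. A pair of vertices is \emph{seen} if it lies in $Y_i\times W_i$ for some recorded rectangle $(Y_i,W_i)$. The list $\Lambda_u$ contains every out-neighbor $v$ of $u$ such that $(u,v)$ is seen, so the function is correct. A vertex $u\in Y$ is declared \emph{heavy} by a sampling test, which accepts it if $\{u\}\times W$ has at least $2\sigma/s$ unseen pairs, and rejects it if there are at most $\sigma/s$.

Each recorded rectangle turns at least $\sigma/s$ pairs into seen pairs in each of its rows. Hence a row belongs to at most $s$ recorded rectangles, and $|\Lambda_u|\le4\delta s=4\sigma/s$. Moreover, each has at least $\sigma/s^3$ rows, so at most $s^4$ rectangles are ever recorded.

To apply \Cref{lem:pairs}, use one coordinate per recorded rectangle, equal to $1$ in $a_u$ for $u\in Y_i$ and in $a'_v$ for $v\in W_i$. Add one coordinate that is $1$ in every $a'_v$ and in $a_u$ for $u\notin Y$, and a symmetric one for $W$. The orthogonal pairs are exactly the unseen pairs of $Y\times W$, and the dimension is at most $q:=s^5$.

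Forming the vectors and all sampling take $\sigma s^{O(1)}\le\sigma^2/s^3$ time per refresh. Thus a refresh costs $O(\sigma^2/s^3+|Y|\sigma/s)$, plus $O(1)$ for each unseen pair of $Y'\times W$. If $|Y'|<\sigma/s^3$, the first term covers these pairs. Otherwise they become seen, and they contribute $O(\sigma^2)$ over \emph{all} searches. Finally, the sets $Y$ of one search are disjoint, so its other terms add up to $O(\sigma^2/s)$.
\qed\end{proof}

\section{Routing along a hierarchy}\label{sec:routing}

In this section and the next we fix a matching $M$. We order the vertices so that edges going backward are confined to certain intervals, and use this order to find either many paths or a separation with few unit vertices in the middle.

\begin{definition}[Hierarchy]
A \emph{hierarchy} of height $i\le\lambda$ consists of sets $T_0=U$ and $T_1,\dots,T_i\subseteq U$, and ordered partitions $\mathcal P_0,\dots,\mathcal P_{i-1}$ of $V$, such that every edge of $G_M$ from a later part of $\mathcal P_j$ to an earlier one has an endpoint in $T_{j+1}$. The \emph{clusters} of level $j<i$ are the sets $(P\cap T_j)\setminus T_{j+1}$, for $P\in\mathcal P_j$.
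\end{definition}

The sets $T_j$ need not be nested. The \emph{level} of a unit vertex $v$ is the largest $j$ with $v\in T_j$. We order $V$ lexicographically, first by the position in $\mathcal P_{i-1}$, then in $\mathcal P_{i-2}$, and so on, and finally by the topological order of $G$. A \emph{$j$-cell} is a maximal set of vertices that agree in $\mathcal P_{i-1},\dots,\mathcal P_j$. In particular, $V$ is the only $i$-cell. Cells are intervals of the order. The \emph{cell of} a unit vertex of level $j$ is the $j$-cell containing it.

\begin{property}\label{prop:backward}
Every edge of $G_M$ that goes backward in this order has a unit endpoint whose cell contains both endpoints.
\end{property}
\begin{proof}
Suppose that the endpoints differ in some partition, and let $\mathcal P_j$ be the one of largest index. They share a $(j+1)$-cell, and one of them is in $T_{j+1}$, so it has level at least $j+1$. If they agree in all partitions, then they share a $0$-cell and the edge is not in $G$. It then comes from $M$, and both endpoints are unit vertices.
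\qed\end{proof}

A \emph{call} to our routing procedure receives a set $X\subseteq V$ of size $x$, two multisets of unit vertices of $X$, called \emph{sources} and \emph{sinks}, and an integer $F$. The call is \emph{small} if $x\le n/Q$. Let $b':=1$ for small calls and $b':=b$ otherwise. We require that $F\ge\max(b',|X\cap T_i|)$, and that $F$ and the sizes of both multisets are at most $\beta x$.

Cut $X$, in order, into $m$ \emph{base blocks} of size $b'$, padding with isolated vertices so that $m$ is the least possible power of two. Let $\idx(v)\in\{0,\dots,m-1\}$ be the index of the base block of $v$. A \emph{$j$-block} is a maximal set on which $\lfloor\idx(v)/2^j\rfloor$ is constant. The \emph{class} of an edge is the least $j$ such that its endpoints share a $j$-block. Define
\[
\pos(v):=3\sum_{j=0}^{\log m}2^j\lfloor\idx(v)/2^j\rfloor,\qquad \Pi:=3m\log(2m),\qquad h:=28c\lambda\Pi .
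\]
The function $\pos$ is non-decreasing along the order, with values in $[0,\Pi]$. For an edge $(u,v)$ of class $j\ge1$,
\begin{equation}\label{eq:gap}
|\pos(u)-\pos(v)|\ge3(2^j-1)\ge2^j+1 .
\end{equation}
The \emph{extent} $\omega$ of a cell is the largest difference of $\pos$ between two of its vertices in $X$. It is either $0$ or at least $3$. For each $j$, the extents of the $j$-cells add up to at most $\Pi$. For a unit vertex $v$, let $\omega(v)$ be the extent of its cell. For each $j<i$ and each $j$-cell of positive extent, its vertices of level $j$ in $X$, if any, form a \emph{star}. A star of level $j$ is a subset of a cluster of level $j$.

The call works on a network with nodes $v^-$ and $v^+$ for each $v\in X$, a \emph{center} for each star, and two nodes $\src$ and $\snk$. Its \emph{implicit} arcs are:
\begin{itemize}
\item an arc $(u^+,v^-)$ for each edge $(u,v)$ of $G_M[X]$, with the class of that edge;
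\item a \emph{closure arc} $(u^-,v^+)$ of class $0$ whenever $u$ reaches $v$ by a path of free vertices inside one base block, including the case $u=v$.
\end{itemize}
Its \emph{explicit} arcs are:
\begin{itemize}
\item an arc $(v^-,v^+)$ for each unit vertex $v$, whose length $\ell(v)$ starts at $1$ and doubles after every $c$ uses;
\item arcs $(v^-,z)$ and $(z,v^+)$ for each vertex $v$ of a star with center $z$, an arc $(\src,v^-)$ for each source $v$, and an arc $(v^+,\snk)$ for each sink $v$. These have length $1$ and are deleted after one use.
\end{itemize}
Every node has an integer label $d$. An implicit arc $(y,y')$ of class $j$ is \emph{admissible} if $\lfloor d(y)/2^j\rfloor>\lfloor d(y')/2^j\rfloor$. An explicit arc $(y,y')$ of length $\ell$ is \emph{admissible} if $d(y)\ge d(y')+\ell$. \Cref{alg:route} shows the procedure.

\begin{algorithm}[t]
\DontPrintSemicolon
\SetKwProg{Fn}{Function}{:}{}
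\Fn{$route(X,\mathit{sources},\mathit{sinks},F)$}{
 $d\gets0$ on all nodes, $P\gets(\src)$\;
 \While{$d(\src)<h$ and fewer than $F$ paths have been output}{
  $y\gets$ the last node of $P$\;
  \uIf{$y=\snk$}{
   output $P$, update or delete its explicit arcs, and set $P\gets(\src)$\;
  }\uElseIf{some arc $(y,y')$ is admissible}{
   append $y'$ to $P$\;
  }\Else{
   $d(y)\gets d(y)+1$, and remove $y$ from $P$ unless $y=\src$\;
  }
 }
}
\caption{\label{alg:route}Function $route$ outputs up to $F$ paths from sources to sinks. If it outputs fewer, then its labels yield a separation (\Cref{lem:cut}). Admissible arcs are found by searches (\Cref{lem:time}).}
\end{algorithm}

The arcs of $P$ are always admissible, so labels strictly decrease along $P$. Hence all labels are at most $h$, and every output path is simple, has at most $h$ arcs, and has explicit arcs of total length at most $h$. A label grows only when all arcs leaving its node are inadmissible, and neither labels nor lengths decrease. Therefore every arc $(y,y')$ that is still present satisfies
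\begin{equation}\label{eq:valid}
d(y)\le d(y')+2^j\ \text{ if it has class $j$},\qquad d(y)\le d(y')+\ell\ \text{ if it has length $\ell$}.
\end{equation}
An arc $(v^-,v^+)$ of a unit vertex is used only while $\ell(v)\le h$. Counting also its two star arcs, each unit vertex is visited by at most $c(\log h+1)+2\le\gamma$ output paths.

The next lemma bounds the running time. Its $O(n^2)$ term is paid once in the whole algorithm, across all matchings and hierarchies.

\begin{lemma}\label{lem:time}
Any sequence of calls can be performed in expected time $O(n^2)$, plus $xn\plog/Q$ for each call on $x$ vertices.
\end{lemma}
\begin{proof}
We have $h=(x/b')\plog$. There are $O(xh)$ label increments, and each node appended to $P$ is later removed by an increment, or belongs to an output path or to the final $P$. Thus a call has $O((x+F)h)=x^2\plog/b'$ iterations. An inadmissible arc stays so until the label of its tail grows. Hence explicit arcs can be scanned with one pointer per node, within the same bound. The at most one edge leaving a vertex that comes from $M$ is tested directly.

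For each $j$-block $I$ and each positive multiple $\theta\le h$ of $2^j$, we keep a search in $G$ with the set $\{v\in I:d(v^-)<\theta\}$. At a node $u^+$, we query for every $j$ the search of the $j$-block of $u$ with $\theta=2^j\lfloor d(u^+)/2^j\rfloor$, if $\theta>0$. An admissible arc is detected at its own class. Conversely, an arc returned for $j$ has class at most $j$, and so it is admissible. Closure arcs are computed in time $O(xb'^2)$, and are found in the same way by $h$ searches per base block, in the graph of these arcs. An iteration makes $O(\lambda)$ search operations. For each $j$ there are $O(mh/4^j)$ searches, on blocks of size $\sigma=2^jb'$.

In a small call we use the plain $O(\sigma^2)$ time searches, for a total of $x^2\plog\le xn\plog/Q$.

In other calls we use \Cref{lem:search} with $s:=Q^3$. The parameters are suitable, since $\sigma\ge b$ and $\log^2(s^5)=O((\log\lambda)^2)$. Each block with $\sigma\le n/Q$ gets its own structure, and so does the closure graph of each base block. Their $O(\sigma^2)$ terms add up to $O(xn/Q)$ for each $j$. All larger blocks, of all calls, use one structure for the whole of $G$. Its shared term is $O(n^2)$, and each of its searches costs $O(n^2/s)=O(\sigma^2/Q)$. Thus, in both cases, the searches for one value of $j$ cost $O(mhb^2/Q)=x^2\plog/Q$. The operations cost $x^2\plog s^2/b\le x^2\plog/Q$.
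\qed\end{proof}

We now show that a call that stops early has found a bottleneck. We say that a source or sink is \emph{unused} if its arc from $\src$ or to $\snk$ is still present.

\begin{lemma}\label{lem:cut}
If a call outputs fewer than $F$ paths, then within the same time we can find a separation $(A,Z,B)$ of $G_M[X]$ with $|Z|\le3F/c$, such that all unused sources are in $A\cup Z$ and all unused sinks are in $B\cup Z$.
\end{lemma}
\begin{proof}
The call ended with $d(\src)=h$. For a unit vertex $v$ put $p^\pm(v):=d(v^\pm)+\pos(v)$ and $r(v):=2\omega(v)+2$. For a free vertex $v$ put $r(v):=0$ and
\[
p^-(v)=p^+(v):=\pos(v)+\min\{d(y^+):(v^-,y^+)\text{ is a closure arc}\}.
\]
In both cases $p^+(v)\le d(v^+)+\pos(v)$ and, by~\eqref{eq:valid}, $p^-(v)\ge d(v^-)+\pos(v)-1$. We claim that every edge $(u,v)$ of $G_M[X]$ satisfies
\begin{equation}\label{eq:drop}
p^+(u)-p^-(v)\le r(u)+r(v).
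\end{equation}
If the edge has class $j$, then by~\eqref{eq:valid} the left side is at most $2^j+1+\pos(u)-\pos(v)$. For $j\ge1$ and a forward edge, this is at most $0$ by~\eqref{eq:gap}. For $j\ge1$ and a backward edge, it is at most $2(\pos(u)-\pos(v))$, and \Cref{prop:backward} gives the claim. For $j=0$ it is at most $2$, which suffices if an endpoint is a unit vertex. If $j=0$ and both are free, then every closure arc $(v^-,y^+)$ gives a closure arc $(u^-,y^+)$, so $p^+(u)\le p^-(v)$.

For a non-integer $\theta\in(\Pi+1,h-1)$, define
\[
A:=\{v:p^+(v)-r(v)>\theta\},\qquad B:=\{v\notin A:p^-(v)+r(v)<\theta\},\qquad Z:=X\setminus(A\cup B).
\]
No free vertex is in $Z$, so this is a separation by~\eqref{eq:drop}. An unused source has $p^-\ge h-1$ and is not in $B$. An unused sink has $p^+\le\Pi+1$ and is not in $A$.

It remains to choose $\theta$. A unit vertex $v$ is in $Z$ only if $\theta$ lies in $J(v):=[p^+(v)-r(v),\,p^-(v)+r(v)]$, a possibly empty interval of length at most $\ell(v)+4\omega(v)+4$. Call $v$ \emph{special} if it has level $i$ or one of its star arcs was used.

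Consider a star with center $z$ and extent $\omega$. Its non-special vertices satisfy $d(v^-)\le d(z)+1$ and $d(v^+)\ge d(z)-1$. Hence their intervals all lie in one window of length $5\omega+6\le7\omega$. The windows of all stars have total length at most $7\lambda\Pi$. Choose $\theta$ uniformly in $(\Pi+1,h-1)$ outside these windows, which leaves a set of measure at least $h/2$. A non-special vertex can then be in $Z$ only if $\omega(v)=0$, and so
\[
\mathbb E|Z|\le\frac2h\Bigl(\sum_{v\text{ unit}}(\ell(v)+4)+4\sum_{v\text{ special}}\omega(v)\Bigr).
\]
A doubling of $\ell(v)$ follows $c$ uses at its current length, and each path has length at most $h$. Thus $\sum_v\ell(v)\le x+Fh/c$. Also $x\le mb'\le\Pi F/3$. The vertices of level $i$ contribute at most $\Pi F$ to the last sum. A path visits each center at most once, so the other special vertices contribute at most $2\lambda\Pi F$. Altogether,
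\[
\mathbb E|Z|\le\frac2h\Bigl(\frac{Fh}{c}+14\lambda\Pi F\Bigr)=\frac{3F}{c}.
\]
All intervals have integer endpoints, so a sweep over the half-integers finds a good $\theta$.
\qed\end{proof}

\section{Building the hierarchy}\label{sec:building}

The paths found by a call may jump through centers, so they need not exist in $G_M$. In this section we build a hierarchy in which these jumps can be simulated by actual paths.

We collect the actual parts of all output paths in a graph $H$ on the vertex set $U$. Consider two consecutive visits of an output path to unit vertices $u$ and $v$. If the path passes through a center between them, we call this step a \emph{jump}. Otherwise we add the edge $(u,v)$ to $H$ and store the corresponding subpath. Each edge of $H$ thus stands for a path of $G_M$ whose inner vertices are free. For a separation $(A,Z,B)$ of $H$ and a set $K\subseteq U$, let $\mu(K):=\min(|K\cap A|,|K\cap B|)$. Let $\mu_j$ be the sum of $\mu(K)$ over all clusters $K$ of level $j$.

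\begin{definition}[Certified hierarchy]
A hierarchy of height $i$ is \emph{certified} by $H$ if $\mu_j\le\gamma|Z|$ for every $j<i$ and every separation $(A,Z,B)$ of $H$.
\end{definition}

Adding edges to $H$ creates no new separation, so it preserves this property.

\begin{lemma}\label{lem:cross}
Consider calls on pairwise disjoint sets, all using one hierarchy of height $i$ certified by $H$, and suppose that their edges have been added to $H$. For every separation $(A,Z,B)$ of $H$, at most $(i+1)\gamma|Z|$ of their output paths start in $A\cup Z$ and end in $B\cup Z$.
\end{lemma}
\begin{proof}
At most $\gamma|Z|$ paths visit $Z$. Each of the others contains a step from $A$ to $B$, which must be a jump. Star arcs are used only once, so a star $K'$ carries at most $\mu(K')$ such jumps. The stars of level $j$ are disjoint subsets of clusters, and $\mu$ is superadditive on disjoint sets. Hence these stars carry at most $\mu_j\le\gamma|Z|$ such jumps, for each $j<i$.
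\qed\end{proof}

To certify new clusters we use the cut-matching game of Khandekar, Rao and Vazirani~\cite{krv}, in the directed form due to Louis~\cite{louis}. It is played on a set $\Omega$ of even size at most $\beta n$. In round $r$ we split $\Omega$ into two halves, and an opponent answers with a permutation $\pi_r$ that exchanges them. This defines a random \emph{walk}, which in step $r$ either stays at its current element $y$ or takes the \emph{move} $(y,\pi_r(y))$, each with probability $1/2$. We include the short analysis for completeness.

\begin{lemma}[\cite{krv,louis}]\label{lem:game}
For some $\tau=O(\lambda^2)$, we can choose the halves in total time $|\Omega|\plog$ so that, w.h.p., after $\tau$ rounds the walk goes from any element to any element with probability at least $1/(2|\Omega|)$.
\end{lemma}
\begin{proof}
Let $w_y\in\mathbb R^\Omega$ list, for each starting element, the current probability of being at $y$, minus $1/|\Omega|$. Then $\sum_yw_y=0$. A round with permutation $\pi$ decreases $\Phi:=\sum_y\|w_y\|^2$ by $\frac14\sum_y\|w_y-w_{\pi(y)}\|^2$. Take a random sign vector, and compute its inner products $\xi_y$ with the vectors $w_y$ by repeating the previous averaging steps on it. Split $\Omega$ at the median $\eta$ of the values $\xi_y$. Then
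\[
\sum_y(\xi_y-\xi_{\pi(y)})^2\ge\sum_y(\xi_y-\eta)^2\ge\sum_y\xi_y^2 .
\]
The last sum has expectation $\Phi$ and is always at most $|\Omega|\Phi$. By Hoeffding's inequality, w.h.p.\ $(\xi_y-\xi_{y'})^2=O(\lambda)\|w_y-w_{y'}\|^2$ for all $y,y'$. Hence $\Phi$ decreases in expectation by $\Omega(\Phi/\lambda)$. Initially $\Phi\le|\Omega|$, so after $O(\lambda^2)$ rounds w.h.p.\ $\Phi\le1/(2|\Omega|)^2$.
\qed\end{proof}

We can now add one level to the hierarchy.

\begin{lemma}\label{lem:level}
Given a hierarchy of height $i$ certified by $H$, with $|T_i|\ge4Qb$, w.h.p.\ we can extend it to a hierarchy of height $i+1$ with $|T_{i+1}|\le|T_i|/2$ that is certified by the updated $H$. This takes calls on sets of total size $n\plog$, and $n\plog$ additional time.
\end{lemma}
We apply the lemma only when all earlier levels were built by it. Thus $|T_i|\le n/2^i$ and $i+1\le\lambda$.
\begin{proof}
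Start with $\mathcal P_i=(V)$ and $T_{i+1}=\emptyset$. To \emph{promote} a vertex is to add it to $T_{i+1}$. All calls use the given hierarchy of height $i$. We process each unfinished part $X$ as follows, where $K:=X\cap T_i$ and $\kappa:=|K|$.

If $\kappa\le1$, then $X$ is finished. If $|X|>n/Q$ and $\kappa<b$, we promote $K$ and $X$ is finished. Otherwise we play the game on a set $\Omega$ with $\beta$ \emph{tokens} for each vertex of $K$. In each round we make two calls on $X$ with $F:=\beta\kappa/2$. In one, the tokens of the first half are the sources and those of the second half are the sinks. In the other, the roles are exchanged.

\emph{Splitting.} Suppose that a call leaves at least $\varepsilon\beta\kappa$ sources, and hence as many sinks, unused. By \Cref{lem:cut} we get a separation $(A,Z,B)$ of $G_M[X]$ with $|Z|\le\kappa/(8\Delta)\le\varepsilon\kappa/2$. Each of $A\cup Z$ and $B\cup Z$ contains at least $\varepsilon\kappa$ vertices of $K$. We abandon the game, promote $Z$, and replace $X$ by two unfinished parts, first $B$ and then $A\cup Z$. Every edge from the second to the first starts in $Z$, as a hierarchy requires. Each new part contains at most $(1-\varepsilon/2)\kappa$ vertices of $K$, so splits are nested at most $\Delta$ deep. Consequently, the splits promote at most $|T_i|/8$ vertices, and the calls have total size $O(\Delta\tau n)$.

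\emph{Finishing.} Otherwise, the output paths of the two calls define most moves of a permutation exchanging the halves, and we complete it with fewer than $2\varepsilon\beta\kappa$ \emph{fake} moves. Suppose that all $\tau$ rounds are played, with $f\le2\tau\varepsilon\beta\kappa$ fake moves in total. Start the walk with mass $1$ on each token. The mass stays uniform, and each move carries mass $1/2$. A token is \emph{bad} if more than $1/8$ of the mass starting at it, or more than $1/8$ of the mass ending at it, takes a fake move. There are at most $8f$ bad tokens, and one backward and one forward pass over the rounds find them. We promote the vertices with at least $\beta/2$ bad tokens, and $X$ is finished. There are at most $16f/\beta\le\kappa/8$ such vertices.

Fewer than $Q$ parts are finished with $|X|>n/Q$ and $\kappa<b$. Therefore $|T_{i+1}|\le|T_i|/8+|T_i|/8+Qb\le|T_i|/2$.

It remains to certify level $i$. Fix a separation $(A,Z,B)$ of the final $H$. Only parts finished by a complete game can have a cluster with $\mu>0$. Consider one, with cluster $K'$, and let $Y$ be the set of tokens of $K\cap A$. Both $Y$ and $\Omega\setminus Y$ contain at least $\beta\mu(K')/2$ tokens that are not bad. If $|Y|\le|\Omega|/2$, then by \Cref{lem:game} each such token in $Y$ sends mass at least $1/4$ out of $Y$, and at least $1/8$ of this unit of mass leaves $Y$ without any fake move. If $|Y|>|\Omega|/2$, the same holds for the mass that each such token outside $Y$ receives from $Y$. In both cases, at least $\beta\mu(K')/8$ moves that are not fake go from $Y$ to $\Omega\setminus Y$. Each is an output path from $A$ to $B\cup Z$.

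The calls of the complete games form $2\tau$ groups, each on pairwise disjoint sets. By \Cref{lem:cross}, $\beta\mu_i/8\le2\tau\lambda\gamma|Z|$. Since $\beta=16\tau\lambda$, we get $\mu_i\le\gamma|Z|$.
\qed\end{proof}

\section{A linear-time algorithm for dense graphs}\label{sec:algorithm}

\Cref{alg:main} combines the previous sections. It keeps an upper bound $F$ on the deficiency, and each of its \emph{phases} either halves this bound or finds many augmenting paths.

\begin{algorithm}[t]
\DontPrintSemicolon
$M\gets\emptyset$, $F\gets2^\lambda$\;
\While{$F\ge4Qb$}{
 start with the hierarchy of height $i=0$ for $G_M$, and with $H$ edgeless\;
 \lWhile{$|T_i|>F$}{add a level by \Cref{lem:level}, and increase $i$}
 $L_0,R_0\gets$ the unmatched vertices of $L$ and of $R$\;
 call $route(V,L_0,R_0,F)$, and add its edges to $H$\;
 \lIf{it output at most $F/8$ paths}{$F\gets F/2$}
 \lElse{augment $M$ along a maximum set of vertex-disjoint $L_0$--$R_0$ paths of $H$}
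}
\lWhile{a search finds an augmenting path}{augment $M$ along it}
\Return $M$\;
\caption{\label{alg:main}The algorithm of \Cref{thm:instance}. The deficiency of $M$ is always at most $F$. The graph $H$ has $n\plog$ edges, so disjoint paths in it can be found by a classical flow algorithm.}
\end{algorithm}

\begin{theorem}\label{thm:instance}
Given an instance on $n$ vertices, we can compute a maximum matching in expected time $O(n^2)$. Afterwards, a path of $G$ joining any matched pair can be reported in time linear in its length.
\end{theorem}
\begin{proof}
Assume first that none of our w.h.p.\ events fails. Consider a phase that starts with deficiency at most $F$. It builds a certified hierarchy of height $i\le\lambda$ with $|T_i|\le F$, so its last call meets our requirements.

Suppose that this call outputs at most $F/8$ paths, and take the separation of \Cref{lem:cut}. Every augmenting path meets $Z$, or has an endpoint among the at most $F/4$ used sources and sinks. Thus the deficiency is at most $3F/c+F/4\le F/2$, and halving $F$ is valid.

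Suppose instead that it outputs more than $F/8$ paths. Let $Z$ be a smallest set meeting all $L_0$--$R_0$ paths of $H$. Let $A$ be the set reached from $L_0\setminus Z$ in $H-Z$, and let $B:=U\setminus(A\cup Z)$. This is a separation of $H$ with $L_0\subseteq A\cup Z$ and $R_0\subseteq B\cup Z$. \Cref{lem:cross} gives $|Z|\ge F/(16\lambda\gamma)$. By Menger's theorem, $H$ has this many vertex-disjoint $L_0$--$R_0$ paths, and they stand for augmenting paths with no unit vertex in common. Hence the deficiency drops by at least $F/(16\lambda\gamma)$.

It follows that there are $\plog$ phases, and that their calls have total size $n\plog$. By \Cref{lem:time}, all calls take expected time $O(n^2)+n^2\plog/Q$. We choose the constant $C$ in $Q=\lambda^C$ so that this is $O(n^2)$. A call on $x$ vertices adds at most $\gamma x$ edges to $H$, so $H$ has $n\plog$ edges. The algorithm of Even and Tarjan~\cite{eventarjan} finds the disjoint paths in time $n^{1.5}\plog$.

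After the last phase the deficiency is below $s:=4Qb$. We find each remaining augmenting path by a traversal of $G_M$, using one search in $G$ whose set consists of the unvisited vertices. For these searches we build a new structure of \Cref{lem:search}. The pair $(n,s^5)$ is suitable, since $\log s=O((\log\lambda)^3)$. There are at most $s$ searches with $O(n)$ operations each, so they take expected time $O(n^2+ns^3)=O(n^2)$.

To obtain an algorithm that never errs, we abort a run that exceeds a large constant times $n^2$ steps. The number of w.h.p.\ events in a run is $O(n^2)$, so by Markov's inequality a run returns a maximum matching with probability at least $1/2$. Its output is a matching in any case, because searches return only actual edges. One plain traversal of $G_M$, in time $O(n^2)$, checks that no augmenting path exists. We repeat until this check succeeds.

Finally, every matched pair comes from an edge of some $H$ or from one of the last traversals, and we keep its stored subpath. Closure arcs are expanded with next-vertex tables, computed together with these arcs and also kept.
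\qed\end{proof}

The two main theorems follow by the classical reductions.

\mainmatching*
\begin{proof}
Direct the edges from one side $L$ to the other side $R$, and apply \Cref{thm:instance}. Let $Y$ be the set reached in $G_M$ from the unmatched vertices of $L$. By K\H{o}nig's argument, $(L\setminus Y)\cup(R\cap Y)$ is a vertex cover of size $|M|$.
\qed\end{proof}

\mainwidth*
\begin{proof}
Add to $G$ two new vertices $v^L\in L$ and $v^R\in R$ for every $v\in V$. Add an edge $(v,v^R)$ for every $v\in V$, and an edge $(u^L,v)$ for every $(u,v)\in E$. Then $u^L$ reaches $v^R$ if and only if $u\ne v$ and $u$ reaches $v$ in $G$. Apply \Cref{thm:instance} to this instance, which has $3|V|$ vertices.

As in~\cite{fulkerson}, making $v$ the successor of $u$ whenever $(u^L,v^R)\in M$ partitions $V$ into $|V|-|M|$ chains. Let $Y$ be as in the previous proof. Each matched pair lies entirely inside or entirely outside $Y$, every unmatched vertex of $L$ is in $Y$, and no unmatched vertex of $R$ is. Hence $\{v:v^L\in Y,\ v^R\notin Y\}$ has at least $|V|-|M|$ elements. It is an antichain because no edge leaves $Y$. Thus the antichain and the chain cover are both optimal.

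Joining consecutive vertices of each chain by the paths of \Cref{thm:instance} gives a cover by $k$ paths. Each has at most $|V|$ vertices, since $G$ is acyclic, so they are reported in time $O(k|V|)=O(|V|^2)$.
\qed\end{proof}

We finish with one further consequence, and with the limits of our result.

\begin{remark}
Finding a maximum set of vertex-disjoint paths between two sets of vertices in a directed graph reduces to bipartite matching on twice as many vertices, by splitting each vertex and joining its two copies. Thus this problem can also be solved in expected time $O(n^2)$.
\end{remark}

\begin{remark}
\Cref{thm:width} gives a minimum path cover in expected time $O(k|V|+|E|)$ whenever $k=\Omega(|V|)$ or $|E|=\Omega(|V|^2)$. It does not give this bound for all $k$, and it does not improve on flow algorithms for sparse graphs, because \Cref{lem:search} pays for every entry of the matrix that it reads, including the zeros. The result is also purely asymptotic: it relies on Coppersmith's algorithm, and on $n$ being very large.
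\end{remark}

\end{document}
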